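\documentclass[onecolumn,11pt]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bmu}{\boldsymbol{\mu}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fGV}{f_{\rm GV}(n,d)}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\rank}{rank}

\title{A Nearly Quadratic Improvement of the\\ Gilbert-Varshamov Bound on the Size of Binary Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Write $A_2(n,d)$ for the largest size of a binary code with length $n$ and minimum distance $d$, and $V(n,d)$ for the volume of a Hamming ball of radius $d$. In 2004, Jiang and Vardy improved the Gilbert-Varshamov bound $A_2(n,d)\ge 2^n/V(n,d-1)$ by a factor of order $n$. We improve it by a factor of $n^{2-o(1)}$. Specifically,
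$$
A_2(n,d)\ \ge\ n^2\,2^{-C\sqrt{\log n\,\log\log n}}\ \frac{2^n}{V(n,d-1)}
$$
for all large $n$, provided that $d/n$ stays bounded away from $0$ and $1/2$. The codes are unions of cosets of a random linear code with $n^{1-o(1)}$ symmetries, and the cosets form an independent set in a dense pseudorandom graph. The same gain holds over every finite field.
\end{abstract}

\section{Introduction}

The size of the largest $q$-ary code with length $n$ and minimum distance $d$ is denoted $A_q(n,d)$. Until Section~VI we take $q=2$, and all logarithms are to base $2$. With $V(n,d)=\sum_{i=0}^d\binom ni$, the classical lower bound of Gilbert~\cite{Gilbert} and Varshamov~\cite{Varshamov} reads
\begin{equation}\label{GV}
A_2(n,d)\ \ge\ \fGV\ :=\ \frac{2^n}{V(n,d-1)} .
\end{equation}
Over large alphabets, algebraic-geometry codes beat the corresponding bound by an exponential factor~\cite{TVZ}. For binary codes of fixed relative distance, very little is known about the growth of the ratio $A_2(n,d)/\fGV$, which we call the \emph{gain}. Jiang and Vardy~\cite{JV} proved that the gain is at least of order $n$, and asked how much further one can go. Every later bound that we know of in the literature also gives a gain of $O(n)$. Our main result nearly squares this factor.

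\begin{theorem}\label{main}
For every $\varepsilon>0$ there is a constant $C$ such that, for all sufficiently large $n$ and all integers $d$ with $\varepsilon n\le d\le(1/2-\varepsilon)n$,
\begin{equation}\label{main-eq}
A_2(n,d)\ \ge\ n^2\,2^{-C\sqrt{\log n\,\log\log n}}\ \frac{2^n}{V(n,d-1)} .
\end{equation}
The bound is met by a union of at most $n$ cosets of a linear code.
\end{theorem}

\noindent{\bf Remark.} In logarithmic form, Theorem~\ref{main} says that
\begin{equation}\label{logform}
\log A_2(n,d)\ \ge\ \log\fGV+(2-o(1))\log n ,
\end{equation}
whereas the coefficient of $\log n$ in~\cite{JV} is $1$. Up to the factor $n^{o(1)}$, this is the counterpart for codes of Klartag's $n^2$ improvement of the Minkowski bound for sphere packings~\cite{Klartag}. It does not decide whether~\eqref{GV} gives the optimal \emph{rate}.

\medskip
Two different ways of gaining a factor $n$ are known. One is symmetry: if a group of order $m$ preserves a code, then words of low weight come in orbits, and a union bound over orbits saves a factor $m$. The other is graph-theoretic: in a sufficiently random-like graph on $2^N$ vertices, the trivial bound on the independence number can be multiplied by about $N$. To use both at once, the vertices of the graph should be cosets that are fixed by the group. If a group of odd order $m$ acts freely on the coordinates, there are at most $2^{n/m}$ such cosets, and the product $mN$ is again at most $n$.

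We construct a code for which both $m$ and $N$ are $n^{1-o(1)}$. A small fraction of its coordinates is arranged in very short orbits, and these supply the fixed cosets. The short orbits are of almost no use to codewords with a large stabilizer. We make up for this by choosing a group whose order has many prime factors, and by using only its characters of maximal order together with the trivial character.

Section~II reviews earlier bounds and identifies the ideas that we borrow. Section~III describes the code and reduces Theorem~\ref{main} to a statement about its coset graph (Proposition~\ref{key}). Section~IV rules out degenerate configurations of low-weight words, by means of an entropy inequality for linear codes (Theorem~\ref{entropy}). Section~V estimates the Fourier coefficients of the coset graph and completes the proof. Section~VI treats other finite fields and colorings of the hypercube, and lists some open problems.

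\section{Comparison with Prior Work}

Throughout this section $d/n$ is fixed. The explicit improvements of~\eqref{GV} that preceded~\cite{JV} are surveyed there, and all of them have bounded gain. Jiang and Vardy obtained a gain of order $n$ by showing that the graph joining words at distance less than $d$ is locally sparse, and applying a form of the Ajtai-Koml\'os-Szemer\'edi theorem~\cite{AKS}. Vu and Wu~\cite{VuWu} extended this to all alphabets. Kim, Liu, and Tran~\cite{KLT} gave a unified proof that covers other metric spaces as well. The gain from this method is the logarithm of the degree, so it is $O(n)$.

For linear codes, Gaborit and Z\'emor~\cite{GZ}, building on Kasami~\cite{Kasami}, obtained a gain of order $n$ at rate $1/2$ and special lengths by counting orbits in double circulant codes. At general rates, a gain of order $\sqrt n$ is due to Hao, Huang, Livshyts, and Tikhomirov~\cite{HHLT}. A gain of order $n$ was recently proved by Yuan and Zhu~\cite{YZ} and by Saglam~\cite{Saglam}. Theorem~\ref{main} exceeds all these bounds by a factor of at least $n^{1-o(1)}$, although our codes need not be linear.

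More is known for Euclidean sphere packings. There, a gain of $n\log n$ was proved by Campos, Jenssen, Michelen, and Sahasrabudhe~\cite{CJMS}, and a gain of $n^2$ by Klartag~\cite{Klartag}. Combining Klartag's method with the symmetries of Venkatesh~\cite{Venkatesh} yields $n^2\log\log n$; see~\cite{AGZ,GGS}. This is a precedent for multiplying a gain from symmetry by a gain of another kind. Klartag's proof deforms an ellipsoid continuously, and we do not use it.

We take the counting of orbits from~\cite{GZ} and the graph-theoretic viewpoint from~\cite{JV}. Lemma~\ref{greedy} is a partite version of the greedy argument of Alon, Krivelevich, and Sudakov~\cite{AlKS} for pseudorandom graphs. The part of our code called the head is a random quasi-abelian code. Such codes were studied by Bazzi and Mitter~\cite{BM} and by Fan and Lin~\cite{FL}, and the averaging over information sets in Lemma~\ref{transitive} is standard in that subject. To our knowledge, the construction of Section~III and the inequality of Theorem~\ref{entropy} are new.

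\section{Gilbert-Varshamov Bound and Coset Graphs}

Let $\cC_0$ be a linear code of minimum distance at least $d$. In its \emph{coset graph}, two cosets of $\cC_0$ are adjacent if their difference contains a word of weight less than $d$. The union of an independent set of cosets is a code of distance at least $d$. Our cosets will be indexed by pairs $(b,w)\in\F_2^a\times\F_2^N$, and we shall pick one coset for each $b$ by means of the following lemma. For a real function $F$ on $\F_2^N$, put $\widehat F(y)=\E_w F(w)(-1)^{y\cdot w}$, where $w$ is uniform.

\begin{lemma}\label{greedy}
Let $N$ be sufficiently large and let $M=2^a\le N/6$. Suppose that for each nonzero $b\in\F_2^a$ we are given a nonnegative function $F_b=F_b'+F_b''$ on $\F_2^N$ such that
$$
F_b'(w)\le 1/4\quad\text{for all }w,\qquad |\widehat{F_b''}(y)|\le 2^{-N/5}\quad\text{for all }y .
$$
Then there are vectors $w_b\in\F_2^N$, one for each $b\in\F_2^a$, with $F_{b+b'}(w_b+w_{b'})<1$ whenever $b\ne b'$.
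\end{lemma}

\begin{proof}
We choose the vectors one at a time. For an index $b$ not yet treated, let $U_b$ be the set of vectors compatible with all choices made so far. We ensure that after $i$ choices each $U_b$ has density at least $2^{-i}$.

Suppose that $b$ is next and that $b'$ comes later. Let $E$ be the set of $w$ such that $F_{b+b'}(w+w')\ge1$ for more than half of the $w'\in U_{b'}$. If $E$ and $U_{b'}$ have densities $\alpha$ and $\alpha'$, then the Cauchy-Schwarz inequality and Parseval's identity give
$$
\frac{\alpha\alpha'}2\ \le\ \E_{w,w'}\,1_E(w)\,1_{U_{b'}}(w')\,F_{b+b'}(w+w')\ \le\ \frac{\alpha\alpha'}4+2^{-N/5}\sqrt{\alpha\alpha'} .
$$
Hence $\alpha\le 2^{4+M-2N/5}$. The union of the sets $E$ over all $b'$ has density at most $M2^{4+M-2N/5}<2^{-M}$, so we may choose $w_b\in U_b$ outside it.
\end{proof}

\subsection{Parameters}

From now on $n$ is large in terms of $\varepsilon$. The letters $c,C$ and the implied constants depend only on $\varepsilon$. Let $H_2$ be the binary entropy function, and put
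$$
\delta=\frac dn,\qquad h=H_2(\delta),\qquad z=\frac{\delta}{1-\delta},\qquad \rho=\frac{1+z}2,\qquad V=V(n,d-1).
$$
A direct calculation and the standard binomial estimates~\cite[Ch.~10]{MWS} give
\begin{equation}\label{volume}
z^{-d}\rho^n=2^{-n(1-h)},\qquad c\,2^{nh}/\sqrt n\ \le\ V\ \le\ 2^{nh}.
\end{equation}

Set $L=\lceil\log n\rceil$, $P=L^4$, and $r=\lceil\sqrt{L/\log L}\,\rceil$. The interval $[P,2P]$ contains at least $cP/\log P$ primes. Cut it into $L$ intervals whose endpoints have ratio $2^{1/L}$. One of these contains $r$ primes $p_1<\dots<p_r$. Let $u=p_1\cdots p_r$, let $t$ be the largest integer with $u^{t+3}\le n$, and put
$$
G=(\Z/u\Z)^t,\qquad m=|G|=u^t,\qquad \sigma=p_1^{-t}.
$$
We have $4r\log L\le\log u\le5r\log L$. Thus $u$ exceeds every fixed power of $L$, while $t\to\infty$ and $t\le r$. It follows that
\begin{equation}\label{sigma}
\log u=O\bigl(\sqrt{\log n\,\log\log n}\,\bigr),\qquad \frac1\sigma\le p_i^t\le\frac2\sigma,\qquad \frac1u\le\sigma\le P^{-3}.
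\end{equation}
Let $\ell=\lfloor n/m\rfloor-1$, and write
$$
n=\ell m+Nu+f,\qquad 0\le f<u .
$$
Then $\ell\ge u^3-1$, $m>n/u^4$, and $m/u\le N<2m/u$. In particular, $N\ge u^2$ and $\sigma\ell\to\infty$. Finally, define integers $k$ and $a$ by
\begin{equation}\label{k}
\frac{m}{128}<\frac{2^kV}{2^n}\le\frac{m}{64},\qquad\qquad \frac N{12}<2^a\le\frac N6 .
\end{equation}

\subsection{The code}

We write $G$ multiplicatively. Let $\widehat G\cong G$ be the group of its characters with values in the algebraic closure of $\F_2$. An orbit of the map $\chi\mapsto\chi^2$ on $\widehat G$ is called a \emph{class}. Identify the group algebra $\F_2[G]$ with the space of binary words indexed by $G$. Since $m$ is odd, $\F_2[G]$ is the direct sum of its minimal ideals $K_\omega$, one for each class $\omega$. The ideal $K_\omega$ consists of the binary words that are linear combinations of the characters in $\omega$, and it is a field with $2^{|\omega|}$ elements. For the class $o$ of the trivial character, $K_o\cong\F_2$ consists of the two constant words. For a subgroup $\Gamma$ of $\widehat G$, we write $\Gamma^\perp\subseteq G$ for the common kernel of its characters.

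Let $T$ be the set of characters of order exactly $u$, so that
$$
|T|=\prod_{i=1}^r(p_i^t-1)\ \ge\ (1-r\sigma)m .
$$
Let $\cT$ be the set of classes contained in $T$, and let $\cT^+=\cT\cup\{o\}$. All classes in $\cT$ have the same size $\nu<u$. We can therefore write
$$
k=k_0+\nu\sum_{\omega\in\cT}s_\omega,\qquad u\le k_0<2u,\qquad s_\omega\in\{s-1,s\},
$$
where $s=\lceil(k-k_0)/|T|\rceil$. Put $s_o=k_0+a$. By~\eqref{volume} and~\eqref{k} we have $k=(1-h)n+O(L)$, whence
$$
c\ell\ \le\ s\ \le\ (1-h)\ell+2r\sigma\ell+O(1).
$$
In particular $s_o\le3u\le s$. Put $\delta'=d/(\ell m)=\delta+O(1/\ell)$ and $h'=H_2(\delta')$. Then
\begin{equation}\label{excess}
s-\ell+\ell h'\ \le\ L\sigma\ell .
\end{equation}

A \emph{message} is an element $\mu=(\mu_\omega)$ of the $\F_2[G]$-module $\cM=\bigoplus_{\omega\in\cT^+}K_\omega^{s_\omega}$. The component $\mu_o$ is a string of $k_0+a$ bits. Its first $f$ bits form the \emph{pad} $\pi(\mu)$, and its last $a$ bits form the \emph{label} of $\mu$. The set $\cM_b$ of messages with label $b$ is $G$-invariant and has $2^k$ elements.

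The group $\widehat G$ has $\prod_i(p_i^t-1)/(p_i-1)\ge m/u$ cyclic subgroups of order $u$. Fix a list $\Gamma_1,\dots,\Gamma_N$ of such subgroups in which none occurs more than twice. Choose vectors $R_{i,\omega},R'_{i,\omega}\in K_\omega^{s_\omega}$ independently and uniformly at random. With $\langle\cdot,\cdot\rangle$ the standard bilinear form over $K_\omega$, define
$$
X_i(\mu)=\sum_{\omega\in\cT^+}\langle\mu_\omega,R_{i,\omega}\rangle\quad(1\le i\le\ell),\qquad
Z_i(\mu)=\sum_{\omega\in\cT,\ \omega\subseteq\Gamma_i}\langle\mu_\omega,R'_{i,\omega}\rangle\quad(1\le i\le N).
$$
The \emph{head} of $\mu$ is the word $X(\mu)=(X_1(\mu),\dots,X_\ell(\mu))$, of length $\ell m$. The function $Z_i(\mu)$ is constant on the $u$ cosets of $\Gamma_i^\perp$, and we keep just one bit per coset. In this way $Z_i(\mu)$ becomes a word of length $u$, called a \emph{block}. It lies in the cyclic code $J_i$ obtained in the same way from $\bigoplus_{\omega\subseteq\Gamma_i\cap T}K_\omega$, and
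$$
\dim J_i=\prod_{j=1}^r(p_j-1)\ \ge\ (1-r/P)u .
$$
The \emph{tail} of $\mu$ is $Z(\mu)=(Z_1(\mu),\dots,Z_N(\mu))$.

For $w\in\F_2^N$, let $\bar w$ be obtained by repeating each bit of $w$ exactly $u$ times. Our encoder is the linear map
$$
\Phi(\mu,w)\ =\ \bigl(X(\mu),\ Z(\mu)+\bar w,\ \pi(\mu)\bigr)\ \in\ \F_2^n .
$$
Replacing $\mu$ by $g\mu$, where $g\in G$, permutes the coordinates within each $X_i$ and within each block, and it leaves the pad unchanged. Hence, for every $w$, the weight of $\Phi(\mu,w)$ depends only on the orbit of $\mu$. Fix a set $\cO_b$ of representatives for the orbits of size $m$ in $\cM_b$, and define
$$
F_b(w)\ =\ \bigl|\{\mu\in\cO_b\ :\ \wt\Phi(\mu,w)<d\}\bigr| .
$$
We call a message \emph{light} if it is nonzero and $\wt X(\mu)<d$.

\begin{proposition}\label{key}
With probability at least $1/2$, all of the following hold:
\begin{enumerate}
\item[(i)] the orbit of every light message has size $m$;
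\item[(ii)] $F_0(0)=0$;
\item[(iii)] the functions $F_b$ with $b\ne0$ satisfy the hypothesis of Lemma~\ref{greedy}.
\end{enumerate}
\end{proposition}

The next two sections prove this proposition. It implies the main theorem as follows.

\begin{proof}[Proof of Theorem~\ref{main}]
Fix an outcome satisfying (i)--(iii), take the vectors $w_b$ from Lemma~\ref{greedy}, and encode each $\mu\in\cM_b$ as $\Phi(\mu,w_b)$. Suppose that distinct messages $\mu\in\cM_b$ and $\mu'\in\cM_{b'}$ give words at distance less than $d$. Then $\mu+\mu'$ is light, so (i) shows that $F_{b+b'}(w_b+w_{b'})\ge1$. This contradicts (ii) if $b=b'$, and it contradicts the choice of the $w_b$ otherwise.

The resulting code is a union of $2^a\le n$ cosets of $\cC_0=\Phi(\cM_0,0)$. By~\eqref{k}, its size is
$$
2^{a+k}\ >\ \frac{Nm}{1536}\cdot\frac{2^n}V\ \ge\ \frac{n^2}{1536\,u^9}\cdot\frac{2^n}V .
$$
Now apply the bound on $\log u$ in~\eqref{sigma}.
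\end{proof}

\section{Which Messages Can Be Light?}

This section concerns the heads alone. We show that a light message involves almost all characters of $G$, and that light messages from different orbits are linearly independent at almost all classes.

Given a linear code, the \emph{rank} of a set of coordinates is the dimension of the projection of the code onto that set. An \emph{information set} is a set of coordinates onto which the code projects bijectively. The code is \emph{transitive} if it is preserved by a transitive group of coordinate permutations.

\begin{lemma}\label{transitive}
Let $\cC$ be a transitive linear code of length $v$ and dimension $\kappa\ge1$. Then
\begin{enumerate}
\item[(a)] $\rank(A)\ge\kappa|A|/v$ for every set $A$ of coordinates;
\item[(b)] $\sum_{x\in\cC}\beta^{\wt x}\le(1+\beta^{v/\kappa})^\kappa$ for every $\beta\in(0,1)$.
\end{enumerate}
\end{lemma}

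\begin{proof}
Let $B$ be the image of a fixed information set under a uniformly random element of the group. Each coordinate lies in $B$ with probability $\kappa/v$. Since $\rank(A)\ge|A\cap B|$, part (a) follows by taking expectations. By convexity, $\beta^{\wt x}\le\E\,\beta^{(v/\kappa)\wt(x_B)}$. Summing over $x\in\cC$ gives~(b).
\end{proof}

If every coordinate of a random codeword equals $1$ with probability at most $\delta$, then its entropy is at most $H_2(\delta)$ times the dimension of the code. Repeating coordinates preserves equality in this bound. The next theorem shows that redundancy of any other kind costs entropy, in proportion to its rank.

We use the two-function hypercontractive inequality~\cite[Ch.~9--10]{OD}. Let $\xi$ be uniform on $\F_2^v$, and let $\xi'$ be obtained by flipping each bit of $\xi$ independently with probability $\delta<1/2$. Then, for real functions $\phi,\phi'$ and with norms taken in the uniform measure,
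\begin{equation}\label{hyper}
\E\,\phi(\xi)\phi'(\xi')\ \le\ \|\phi\|_p\,\|\phi'\|_p,\qquad p=2(1-\delta).
\end{equation}

\begin{theorem}\label{entropy}
There is a positive continuous function $\eta(\delta,\alpha)$, defined for $0<\delta<1/2$ and $\alpha>0$, with the following property. Let $\cC\subseteq\F_2^\Omega$ be a linear code with information set $B$. Let $X$ be a random vector with values in $\cC$ such that
$$
\Pr(X_i=1)\le\delta\quad\text{for all }i,\qquad \Pr(X_i\ne X_j)\ge\alpha\quad\text{for all }i\ne j .
$$
Then its entropy satisfies
$$
H(X)\ \le\ |B|\,H_2(\delta)-\eta(\delta,\alpha)\rank(\Omega\setminus B).
$$
\end{theorem}

\begin{proof}
Define $h$ and $z$ from $\delta$ as before, and put $\Delta=|B|h-H(X)$. The function $\tau(x)=-x\log\delta-(1-x)\log(1-\delta)$ is affine and increasing, with $\tau\ge H_2$ and $\tau(\delta)=h$.

Each coordinate outside $B$ is a linear form in the coordinates in $B$. These forms are the rows of a matrix whose columns are indexed by $B$. Choose a largest set $A\subseteq\Omega\setminus B$ for which there are \emph{disjoint} sets $B_1,B_2\subseteq B$ such that the submatrices $A\times B_1$ and $A\times B_2$ are both square and invertible. Put $v=|A|$, which may be $0$, and let $B_3=B\setminus(B_1\cup B_2)$.

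\emph{Step 1: the set $A$ is small.} We first put~\eqref{hyper} in entropic form, by the usual duality (cf.~\cite{CCE}). Let $Y,Y'$ be any jointly distributed random vectors in $\F_2^v$. Put $\phi(y)=(2^v\Pr(Y=y))^{1/p}$, and define $\phi'$ from $Y'$ in the same way. Both functions have $p$-norm $1$. By~\eqref{hyper}, the function $Q(y,y')=\Pr(\xi=y,\xi'=y')\phi(y)\phi'(y')$ has sum at most $1$. Hence
\begin{equation}\label{entropic}
H(Y,Y')\ \le\ -\E\log Q(Y,Y')\ =\ v+\sum_{i=1}^v\tau\bigl(\Pr(Y_i\ne Y_i')\bigr)-\frac{2v-H(Y)-H(Y')}{p}.
\end{equation}

Write $X_A=\Lambda_1X_{B_1}+\Lambda_2X_{B_2}+\Lambda_3X_{B_3}$, with $\Lambda_1$ and $\Lambda_2$ invertible, and take
$$
Y=\Lambda_1^{-1}X_A,\qquad Y'=\Lambda_1^{-1}(\Lambda_2X_{B_2}+\Lambda_3X_{B_3}).
$$
Then $Y+Y'=X_{B_1}$, and both $H(Y\mid X_{B_3})$ and $H(Y'\mid X_{B_3})$ are at most $vh$. Given $X_{B_3}$, the pair $(Y,Y')$ determines $X$. Apply~\eqref{entropic} conditionally on $X_{B_3}$ and average. Since $2/p=1+z$, we get
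$$
H(X\mid X_{B_3})\ \le\ v+vh-(1+z)(1-h)v\ =\ 2vh-z(1-h)v .
$$
As $H(X_{B_3})\le|B_3|h$, this proves that $z(1-h)v\le\Delta$.

\emph{Step 2: the remaining rows.} Let $U$ be the span of the coordinate forms indexed by $A\cup B_1\cup B_2$, and let $j\notin A\cup B$. Adding suitable rows from $A$ to row $j$, we obtain a row $x_1$ that vanishes on $B_1$, and likewise a row $x_2$ that vanishes on $B_2$. If there were distinct $b_1,b_2\in B_3$ with $x_1(b_1)\ne0$ and $x_2(b_2)\ne0$, we could add $j,b_1,b_2$ to $A,B_1,B_2$ respectively, contradicting maximality.

So either one of $x_1,x_2$ vanishes on $B_3$, or their restrictions to $B_3$ are supported on the same single point. Thus the form $X_j$ lies in $U$, or in $X_b+U$ for some $b\in B_3$. Let $B^*$ be the set of all $b$ that arise in this way. Then
\begin{equation}\label{rankbound}
\rank(\Omega\setminus B)\ \le\ 3v+|B^*| .
\end{equation}

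\emph{Step 3: the set $B^*$ is small.} Let $b\in B^*$, and choose $j\notin B$ such that $W=X_b+X_j$ is determined by $X_{A\cup B_1\cup B_2}$. Put $e=\Pr(W=1)\ge\alpha$ and $x=\Pr(X_b=1\mid W=0)$. The number $(1-e)x+e/2$ is the average of $\Pr(X_b=1)$ and $\Pr(X_j=1)$, so it is at most $\delta$. With $\eta_1=\tau(1/2)-1>0$, we obtain
$$
H(X_b\mid W)\ \le\ (1-e)\tau(x)+e\bigl(\tau(1/2)-\eta_1\bigr)\ \le\ h-\eta_1\alpha .
$$
Revealing $X_{A\cup B_1\cup B_2}$ first and $X_{B_3}$ afterwards gives $H(X)\le3vh+|B_3|h-\eta_1\alpha|B^*|$. Therefore $\eta_1\alpha|B^*|\le\Delta+v$.

Together with Step~1 and~\eqref{rankbound}, this bounds $\rank(\Omega\setminus B)$ by $\Delta$ times a positive continuous function of $\delta$ and $\alpha$.
\end{proof}

The next lemma is the reason for our choice of $G$ and $T$. The set $T$ misses at most a fraction $r\sigma$ of the whole group $\widehat G$, but it misses a much larger fraction of each proper subgroup.

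\begin{lemma}\label{subgroup}
If $\Gamma$ is a proper subgroup of $\widehat G$ that meets $T$, then $|\Gamma\cap(T\cup\{1\})|\le(1-P\sigma/4)\,|\Gamma|$.
\end{lemma}

\begin{proof}
The group $\Gamma$ is the product of its Sylow subgroups. For some $i$, its Sylow $p_i$-subgroup has order at most $p_i^{t-1}\le2/(P\sigma)$. The product $\Gamma'$ of the other Sylow subgroups is disjoint from $T$ and has at least $P\sigma|\Gamma|/2$ elements. Since $\Gamma$ meets $T$ and $r\ge2$, we have $|\Gamma'|\ge2$. So at least half of $\Gamma'$ lies outside $T\cup\{1\}$.
\end{proof}

For a tuple of messages $\bmu=(\mu_1,\dots,\mu_j)$, let $D(\bmu)$ be the set of classes $\omega\in\cT$ at which $\mu_{1,\omega},\dots,\mu_{j,\omega}$ are linearly dependent over $K_\omega$. We call $\bmu$ \emph{generic} if the ideal
$$
I(\bmu)=\bigoplus_{\omega\in\cT\setminus D(\bmu)}K_\omega
$$
has codimension at most $m/L^2$ in $\F_2[G]$. This property does not depend on the random choices.

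\begin{proposition}\label{heads}
Let $\cE$ be the event that every light message has an orbit of size $m$, and that every tuple of at most $2L$ light messages from distinct orbits is generic. Then $\Pr(\cE)=1-o(1)$.
\end{proposition}

\begin{proof}
The \emph{type} of a $j$-tuple $\bmu$ is the submodule $\cU=\bigoplus_{\omega\in\cT^+}\cU_\omega$ of $\F_2[G]^j$, where $\cU_\omega\subseteq K_\omega^j$ is the column space of the matrix with rows $\mu_{1,\omega},\dots,\mu_{j,\omega}$. Write $\kappa$ for the dimension of $\cU$ over $\F_2$. At most $\prod_\omega|\cU_\omega|^{s_\omega}\le2^{s\kappa}$ tuples have type $\cU$. For each of them, the $\ell$ vectors $(X_i(\mu_1),\dots,X_i(\mu_j))$ are independent and uniform on $\cU$. So the tuple of heads is uniform on $\cU^\ell$.

Let $\cY\subseteq\cU^\ell$ be a nonempty set that is invariant under $G$ and under permutations of the $\ell$ entries. Let $Y\in\cU$ be the first entry of a uniformly random element of $\cY$. By subadditivity of entropy, $|\cY|\le2^{\ell H(Y)}$. Hence the expected number of tuples of type $\cU$ whose heads lie in $\cY$ is at most
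\begin{equation}\label{count}
2^{(s-\ell)\kappa+\ell H(Y)} .
\end{equation}

\emph{Step 1: a crude distance bound.} Let $\alpha=\delta/2$ and $j=1$, and let $\cY$ consist of the words of weight less than $\alpha\ell m$. By invariance, each coordinate of $Y$ equals $1$ with probability at most $\alpha$, so $H(Y)\le\kappa H_2(\alpha)$. By~\eqref{excess}, the quantity~\eqref{count} is at most $2^{-c\ell\kappa}$. There are at most $m^\kappa$ ideals of dimension $\kappa$. Summing over $\kappa\ge1$, we see that with probability $1-o(1)$,
\begin{equation}\label{crude}
\wt X(\mu)\ \ge\ \alpha\ell m\qquad\text{for all }\mu\ne0 .
\end{equation}

\emph{Step 2: applying Theorem~\ref{entropy}.} For a general type $\cU$, let $\cY$ consist of the tuples of heads $(x_1,\dots,x_j)$ in $\cU^\ell$ that satisfy two conditions:
\begin{itemize}
\item $\wt x_i<d$ for every $i$;
\item $\wt(gx_i+g'x_{i'})\ge\alpha\ell m$ for all $i,i'$ and $g,g'\in G$ such that the map $y\mapsto gy_i+g'y_{i'}$ is not identically zero on $\cU$.
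\end{itemize}
For a tuple $\bmu$ of type $\cU$, the map in the second condition vanishes exactly when $g\mu_i+g'\mu_{i'}=0$. So if~\eqref{crude} holds, every tuple of light messages of type $\cU$ has its heads in $\cY$.

Regard $\cU$ as a code of length $jm$. Whenever several coordinates agree on all of $\cU$, keep only one of them. Call the resulting coordinate set $\Omega$, and let $B\subseteq\Omega$ be an information set. The set $\cY$ has the required invariance, and we may assume that it is nonempty. By this invariance, the probability that a coordinate of $Y$ equals $1$ is the average over $\cY$ of some $\wt(x_i)/(\ell m)$. Likewise, the probability that two coordinates differ is the average of some $\wt(gx_i+g'x_{i'})/(\ell m)$. Thus Theorem~\ref{entropy} applies to $Y$, with $\eta=\eta(\delta',\alpha)\ge c$. By~\eqref{excess}, the quantity~\eqref{count} is at most
\begin{equation}\label{count2}
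2^{\,\ell\,(L\sigma\kappa-\eta\rank(\Omega\setminus B))} .
\end{equation}

\emph{Step 3: single messages.} For $j=1$, the type is an ideal, corresponding to a set $S\subseteq T\cup\{1\}$ of $\kappa$ characters. At most $2^{3u}$ messages have $S=\{1\}$. The head of such a message consists of $\ell$ independent uniform bits, each repeated $m$ times. It is light with probability at most $2^{-\ell(1-h')}$, so with probability $1-o(1)$ none of these messages is light.

Now suppose that $S$ meets $T$, and let $\Gamma$ be the group generated by $S$. We may identify $\Omega$ with $G/\Gamma^\perp$, which has $|\Gamma|$ elements. Lemma~\ref{transitive}(a) gives
$$
\rank(\Omega\setminus B)\ \ge\ \kappa\,(1-\kappa/|\Gamma|).
$$
If $\kappa\le m/2$, then $1-\kappa/|\Gamma|\ge P\sigma/4$. This is clear when $\Gamma=\widehat G$, and otherwise it follows from Lemma~\ref{subgroup}. In that case~\eqref{count2} is at most $2^{-\kappa\sigma\ell(\eta P/4-L)}\le m^{-2\kappa}$, and the sum over all such ideals is $o(1)$.

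Consequently, with probability $1-o(1)$, every light message has $\kappa>m/2$. Its set $S$ then generates $\widehat G$, so its stabilizer in $G$ is trivial.

\emph{Step 4: tuples.} Let $1\le j\le2L$. By Step~3, a $j$-tuple of light messages from distinct orbits may be assumed to have a type in which no two of the $jm$ coordinates agree, and whose projection to each of the $j$ copies of $\F_2[G]$ has dimension greater than $m/2$.

Suppose that such a type has $jm-\kappa>P\sigma m$. Then one of the copies has at least $P\sigma m/j$ coordinates outside $B$. Applying Lemma~\ref{transitive}(a) to that copy gives $\rank(\Omega\setminus B)\ge P\sigma m/(4L)$. So~\eqref{count2} is at most $2^{\sigma\ell m(2L^2-\eta L^3/4)}$. Each $\cU_\omega$ is spanned by $j$ vectors of $K_\omega^j$, so there are at most $2^{j^2m}\le2^{4L^2m}$ types. The sum over these types and over $j$ is $o(1)$.

It remains to consider types with $jm-\kappa\le P\sigma m$. Every class $\omega$ that lies in $D(\bmu)$ or outside $\cT^+$ contributes at least $|\omega|$ to $jm-\kappa$. Hence $I(\bmu)$ has codimension at most $P\sigma m+1\le m/L^2$, and $\bmu$ is generic.
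\end{proof}

\section{How Random Is the Coset Graph?}

We now bring in the tails and estimate moments of the Fourier coefficients of $F_b$. On the event $\cE$, only generic tuples contribute to these moments.

Put $\gamma=n^{-20}$. For a binary vector $y$ of length $v$, let $\|y\|=\min\{\wt y,\,v-\wt y\}$. We write $\one$ for an all-one vector. Call a transitive linear code \emph{thick} if it has length $v\le n$ and codimension at most $v/L^2$. The codes $J_i$ are thick. So is the ideal $I_T=\bigoplus_{\omega\in\cT}K_\omega$, and so is $I(\bmu)$ for generic $\bmu$. For a thick code $\cC$ and any $\beta\le1-c$, Lemma~\ref{transitive}(b) applied to the dual code gives
\begin{equation}\label{dual}
\sum_{0\ne Y\in\cC^\perp}\beta^{\wt Y}\ \le\ (1+\beta^{L^2})^n-1\ \le\ \gamma^2 .
\end{equation}

Let $x$ be uniform on a coset $x_0+\cC$ of any linear code of length $v$. For a complex function $\phi$ on $\F_2$, put $\phi_\pm=(\phi(0)\pm\phi(1))/2$. The MacWilliams identity states that
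\begin{equation}\label{MW}
\E\prod_{i=1}^v\phi(x_i)\ =\ \sum_{Y\in\cC^\perp}(-1)^{Y\cdot x_0}\,\phi_+^{\,v-\wt Y}\phi_-^{\,\wt Y}.
\end{equation}
We use it in two ways. First, if $\cC$ is thick and $\phi$ takes values in $[z,1]$, then~\eqref{dual} gives
\begin{equation}\label{real}
\E\prod_{i=1}^v\phi(x_i)\ \le\ (1+\gamma^2)\,\phi_+^v .
\end{equation}
Second, let $\phi(0)=1$ and $\phi(1)=\zeta$, where $|\zeta|=z$. Put $\beta=(1+z^2)/(1+z)^2<1$. Then $|\phi_\pm|\le\rho$ and $|\phi_+\phi_-|\le\beta\rho^2$, so that
\begin{equation}\label{complex}
\bigl|\phi_+^{\,v-\wt Y}\phi_-^{\,\wt Y}\bigr|\ \le\ \rho^v\beta^{\|Y\|} .
\end{equation}
We combine this with Cauchy's estimate: for a polynomial $A(\zeta)=\sum_iA_i\zeta^i$ and any integer $e$,
\begin{equation}\label{cauchy}
\Bigl|\sum_{i<e}A_i\Bigr|\ \le\ \frac{z^{1-e}}{1-z}\,\max_{|\zeta|=z}|A(\zeta)| .
\end{equation}

The first lemma shows that, for messages with $D(\mu)=\varnothing$, counting orbits saves the full factor $m$.

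\begin{lemma}\label{sharp}
Fix $b\in\F_2^a$ and $w\in\F_2^N$. Conditionally on any values of the vectors $R_{i,o}$,
$$
\sum_{\mu\in\cO_b,\ D(\mu)=\varnothing}\Pr\bigl(\wt\Phi(\mu,w)<d\bigr)\ \le\ \frac1{20}.
$$
\end{lemma}

\begin{proof}
Let $v=n-f$. If $D(\mu)=\varnothing$, the word $x=(X(\mu),Z(\mu)+\bar w)$ is uniform on a coset of $\cC=I_T^\ell\times J_1\times\dots\times J_N$. All words of $\cC$ have even weight, so $\one\in\cC^\perp$.

Expand the polynomial $\E\,\zeta^{\wt x}$ by~\eqref{MW}. Up to sign, the terms $Y=0$ and $Y=\one$ are $((1\pm\zeta)/2)^v$. By~\eqref{dual} and~\eqref{complex}, the other terms have total modulus at most $2\rho^v((1+\gamma^2)^{\ell+N}-1)$ on the circle $|\zeta|=z$. Hence~\eqref{cauchy} gives
$$
\Pr(\wt x<e)\ \le\ 2^{1-v}\,V(v,e-1)+\gamma z^{-e}\rho^v .
$$

Take $e=d-\wt\pi(\mu)$ and sum over all $\mu\in\cM_b$ with $D(\mu)=\varnothing$. The pad is uniformly distributed among these messages, and each orbit is counted $m$ times. Moreover, $\sum_{\pi\in\F_2^f}V(v,d-1-\wt\pi)=V$. By~\eqref{volume} and~\eqref{k}, the sum in the lemma is therefore at most
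\[
\frac{2^k}m\Bigl(\frac{2V}{2^n}+\gamma z^{-d}\rho^n\Bigr)\ \le\ \frac1{32}+o(1).\qedhere
\]
\end{proof}

In all other estimates we can afford to lose powers of $n$. For a message $\mu$, define
$$
e_\mu=d-\wt X(\mu)-\wt\pi(\mu),\qquad \lambda_\mu=z^{-e_\mu}\rho^{Nu},\qquad
\psi_\mu(y)=\E_w\,(-1)^{y\cdot w}\,1\bigl[\wt(Z(\mu)+\bar w)<e_\mu\bigr].
$$
Then $|\psi_\mu(y)|\le\psi_\mu(0)\le1$, and
\begin{equation}\label{Fhat}
\widehat{F_b}(y)\ =\ \sum_{\mu\in\cO_b}\psi_\mu(y).
\end{equation}
Only light messages contribute to this sum.

Given a tuple $\bmu$, call the $i$th block \emph{spoiled} if $\Gamma_i$ contains a class from $D(\bmu)$. A class in $\cT$ lies in exactly one cyclic subgroup of order $u$, so at most $2|D(\bmu)|$ blocks are spoiled. Put $Q(\bmu)=C_0\,16^{u|D(\bmu)|}$, where $C_0$ is a sufficiently large constant.

\begin{lemma}\label{tails}
Fix a tuple $\bmu=(\mu_1,\dots,\mu_j)$. Condition on all the vectors $R_{i,\omega}$, and on the vectors $R'_{i,\omega}$ of the spoiled blocks. Then the tails $Z(\mu_1),\dots,Z(\mu_j)$ are independent, and each entry $\mu$ of $\bmu$ satisfies
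\begin{enumerate}
\item[(a)] $\Pr(\wt Z(\mu)<e_\mu)\le Q(\bmu)\lambda_\mu$;
\item[(b)] $\E\,\psi_\mu(0)^v\le Q(\bmu)\lambda_\mu\,2^{-(v-1)N}$ for $v=1,2,3$;
\item[(c)] $|\E\,\psi_\mu(y)|\le Q(\bmu)\lambda_\mu\,\gamma^{\|y\|}$ for all $y\in\F_2^N$.
\end{enumerate}
\end{lemma}

\begin{proof}
If the $i$th block is not spoiled, then $Z_i(\mu_1),\dots,Z_i(\mu_j)$ are independent and uniform on $J_i$. Different blocks are independent, and the spoiled blocks are fixed. This proves the first assertion.

In each part we bound an expectation that factors over the blocks. The factor of a spoiled block has modulus at most $1\le4^u\gamma\rho^u$. All our bounds for an unspoiled block are at least $\gamma\rho^u$, so they hold for a spoiled block after multiplication by $4^u$. This accounts for the factor $16^{u|D(\bmu)|}$, and it remains to treat unspoiled blocks.

(a) The probability is at most $z^{-e_\mu}\E\,z^{\wt Z(\mu)}$. By~\eqref{real}, each block contributes at most $(1+\gamma^2)\rho^u$.

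(b) Let $w^1,\dots,w^v$ be independent and uniform on $\F_2^N$. Then
$$
\E\,\psi_\mu(0)^v\ \le\ z^{-e_\mu}\,\E\,z^{\frac1v\sum_{l=1}^v\wt(Z(\mu)+\bar w^l)} .
$$
In a given block, condition on the corresponding bits of $w^1,\dots,w^v$. They are all equal with probability $2^{1-v}$, and then~\eqref{real} gives the bound $(1+\gamma^2)\rho^u$. Otherwise~\eqref{real} applies with $\phi_+\le(z^{1/3}+z^{2/3})/2\le(1-c)\rho$, and gives at most $\gamma^2\rho^u$. So each block contributes at most $(1+\gamma)2^{1-v}\rho^u$.

(c) Apply~\eqref{cauchy} to $A(\zeta)=\E\,(-1)^{y\cdot w}\zeta^{\wt(Z(\mu)+\bar w)}$, where the expectation is over both $w$ and the tail. By~\eqref{MW}, the factor of the $i$th block is
$$
\sum_{Y\in J_i^\perp,\ \wt Y\equiv y_i\ (\mathrm{mod}\ 2)}\phi_+^{\,u-\wt Y}\phi_-^{\,\wt Y},\qquad \phi_\pm=\frac{1\pm\zeta}2 .
$$
Recall that $u$ is odd and $\one\in J_i^\perp$. By~\eqref{dual} and~\eqref{complex}, this factor is within $2\gamma^2\rho^u$ of $\phi_+^u$ if $y_i=0$, and of $\phi_-^u$ if $y_i=1$. Thus every factor has modulus at most $(1+\gamma)\rho^u$.

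For each $\zeta$, one of $|\phi_+|$ and $|\phi_-|$ is at most $\sqrt\beta\,\rho$. Hence either all the factors with $y_i=0$, or all those with $y_i=1$, have modulus at most $\gamma\rho^u$. In both cases this concerns at least $\|y\|$ blocks.
\end{proof}

\begin{lemma}\label{sum}
Let $b\in\F_2^a$ and $1\le j\le2L$. Then
$$
\sum_{\bmu\in\cM_b^j\ \text{generic}}\ \E\prod_{i=1}^j\bigl(Q(\bmu)\lambda_{\mu_i}\bigr)\ \le\ n^{2j},
$$
and the tuples with $D(\bmu)\ne\varnothing$ contribute at most $2^{-u}$ to this sum.
\end{lemma}

\begin{proof}
Let $\bmu$ be generic, and condition on the vectors $R_{l,\omega}$ with $\omega\in D(\bmu)\cup\{o\}$. The $j\ell$ words $X_l(\mu_i)$ are then independent and uniform on cosets of the thick code $I(\bmu)$. By~\eqref{real},
$$
\E\prod_{i=1}^j\lambda_{\mu_i}\ \le\ \prod_{i=1}^j\Bigl(2z^{-d}\rho^{\,n-f}z^{\wt\pi(\mu_i)}\Bigr).
$$

Now draw $\bmu$ uniformly from all of $\cM_b^j$. Its components at different classes are independent, and $\prod_iz^{\wt\pi(\mu_i)}$ has mean $\rho^{fj}$. A given class $\omega\in\cT$ lies in $D(\bmu)$ with probability at most $\sum_{i=0}^{j-1}|K_\omega|^{i-s_\omega}\le2^{j+1-s}$. So the generic tuples with $D(\bmu)=D$ contribute at most
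$$
\bigl(2C_0\,2^kz^{-d}\rho^n\bigr)^j\,2^{(4uj+j+1-s)|D|}\ \le\ (Cn^{3/2})^j\,2^{-s|D|/2}.
$$
Here we used~\eqref{volume},~\eqref{k}, and $s\ge cu^3$. The sum of $2^{-s|D|/2}$ over all nonempty $D\subseteq\cT$ is at most $2m\,2^{-s/2}$, and both claims follow.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
The event $\cE$ of Proposition~\ref{heads} implies (i). Note that $\cE$ depends only on the vectors $R_{i,\omega}$.

\emph{The linear subcode.} On $\cE$, only generic messages contribute to $F_0(0)$. Apply Lemma~\ref{sharp} to those with $D(\mu)=\varnothing$, and Lemmas~\ref{tails}(a) and~\ref{sum} to the others. This gives $\E[1_\cE F_0(0)]\le1/20+2^{-u}$. So the probability that $\cE$ holds and (ii) fails is at most $1/10$.

\emph{The mean of $F_b$.} Let $b\ne0$. Expand $\widehat{F_b}(0)^{2L}$ by~\eqref{Fhat}, and collect equal messages. Each of the at most $(2L)^{2L}$ partitions of the $2L$ factors, into parts of sizes $v_1,\dots,v_j$, gives a sum of products $\prod_i\psi_{\mu_i}(0)^{v_i}$ over tuples of distinct elements of $\cO_b$. On $\cE$, only generic tuples contribute. The terms are nonnegative, so we may restrict to generic tuples and then drop the indicator of $\cE$. There are three cases.
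\begin{itemize}
\item All $v_i=1$ and $D(\bmu)=\varnothing$. The factors are independent given the vectors $R_{i,o}$. By Lemma~\ref{sharp}, averaged over $w$, these terms have total expectation at most $20^{-2L}$.
\item All $v_i=1$ and $D(\bmu)\ne\varnothing$. By Lemmas~\ref{tails}(b) and~\ref{sum}, the total is at most $2^{-u}$.
\item Some $v_i\ge2$. Use Lemma~\ref{tails}(b) with $v=2$ for this factor, and with $v=1$ for the others. By Lemma~\ref{sum}, the total is at most $(2L)^{2L}n^{4L}2^{-N}\le2^{-u}$.
\end{itemize}
Markov's inequality now gives
\begin{equation}\label{mean}
\Pr\bigl(\cE\text{ and }\widehat{F_b}(0)>1/10\bigr)\ \le\ 2^{-2L}+10^{2L}\,2^{1-u}\ =\ O(n^{-2}).
\end{equation}

\emph{The other Fourier coefficients.} Fix values of the vectors $R_{i,\omega}$ for which $\cE$ holds, and expand $\widehat{F_b}(y)^4$ in the same way. There are $15$ partitions, and again only generic tuples contribute. If some $v_i=1$, use Lemma~\ref{tails}(c) for that factor, and Lemma~\ref{tails}(b) with $v=1$ for the others. Otherwise the sizes are $(2,2)$ or $(4)$, and we use Lemma~\ref{tails}(b) with $v=2$ twice, or with $v=3$ once. In every case, the expectation over the tails satisfies
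$$
\Bigl|\E\prod_i\psi_{\mu_i}(y)^{v_i}\Bigr|\ \le\ \bigl(\gamma^{\|y\|}+4^{-N}\bigr)\prod_i\bigl(Q(\bmu)\lambda_{\mu_i}\bigr).
$$
The right side is nonnegative, so we may now average over the heads and drop the indicator of $\cE$. By Lemma~\ref{sum},
\begin{equation}\label{fourth}
\E\bigl[1_\cE\,\widehat{F_b}(y)^4\bigr]\ \le\ 15\,n^8\bigl(\gamma^{\|y\|}+4^{-N}\bigr).
\end{equation}

If $\|y\|\ge N/10$, then $\gamma^{\|y\|}\le4^{-N}$. A union bound over these $y$ yields
\begin{equation}\label{high}
\Pr\Bigl(\cE\text{ and }\max_{\|y\|\ge N/10}|\widehat{F_b}(y)|>2^{-N/5}\Bigr)\ \le\ 30\,n^8\,2^{-N/5}\ =\ O(n^{-2}).
\end{equation}
For the remaining $y$, we use~\eqref{fourth} in the form $\E[1_\cE|\widehat{F_b}(y)|]\le2n^2(n^{-5\|y\|}+2^{-N/2})$. Since $H_2(1/10)<0.47$,
\begin{equation}\label{low}
\E\Bigl[1_\cE\sum_{0<\|y\|<N/10}|\widehat{F_b}(y)|\Bigr]\ \le\ 4n^2\Bigl(\sum_{i\ge1}n^{-4i}+2^{-0.03N}\Bigr)\ =\ O(n^{-2}).
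\end{equation}

There are fewer than $n$ labels. So, outside a subset of $\cE$ of probability $o(1)$, the events in~\eqref{mean} and~\eqref{high} fail and the sum in~\eqref{low} is at most $1/20$, simultaneously for all $b\ne0$. Let $F_b'$ be the part of the Fourier expansion of $F_b$ with $\|y\|<N/10$, and let $F_b''$ be the rest. As $F_b\ge0$, we have $|\widehat{F_b}(\one)|\le\widehat{F_b}(0)$. Therefore $F_b'\le2/10+1/20=1/4$ everywhere, and (iii) holds.

Altogether, (i)--(iii) hold with probability at least $9/10-o(1)$.
\end{proof}

This completes the proof of Theorem~\ref{main}.

\section{Generalizations and Open Problems}

The argument works over every finite field. Let $V_q(n,d)=\sum_{i=0}^d\binom ni(q-1)^i$.

\begin{theorem}\label{qary}
For every prime power $q$ and every $\varepsilon>0$ there is a constant $C$ such that, for all sufficiently large $n$ and all integers $d$ with $\varepsilon n\le d\le(1-1/q-\varepsilon)n$,
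$$
A_q(n,d)\ \ge\ n^2\,2^{-C\sqrt{\log n\,\log\log n}}\ \frac{q^n}{V_q(n,d-1)} .
$$
\end{theorem}

\begin{proof}
Let $q\ge3$, and allow constants to depend on $q$. Keep the parameters $L,P,r,u,G,\ell,N,f$. For large $n$, the number $u$ is coprime to $q(q-1)$. Work over $\F_q$, with classes defined by $\chi\mapsto\chi^q$, and compare words by their differences. Measure entropies and counts in base $q$. With $H_q$ the $q$-ary entropy function, put
$$
h=H_q(\delta),\qquad z=\frac{\delta}{(q-1)(1-\delta)},\qquad \rho=\frac{1+(q-1)z}q,\qquad V=V_q(n,d-1).
$$
Take $k$ and $a$ maximal subject to $q^{k-n}V\le m/64$ and $q^a\le N/6$. Lemma~\ref{greedy} holds with the additive characters of $\F_q^N$; it suffices to treat each pair of labels in one order. The bound in Lemma~\ref{transitive}(b) becomes $(1+(q-1)\beta^{v/\kappa})^\kappa$, which still gives~\eqref{dual}. Three parts of the proof need more than a change of notation.

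\emph{Theorem~\ref{entropy}.} The hypotheses become $\Pr(X_i\ne0)\le\delta$ and $\Pr(X_i\ne\theta X_j)\ge\alpha$ for all $i\ne j$ and $\theta\in\F_q^*$. Let $\varpi$ be the distribution with mass $1-\delta$ at $0$ and mass $\delta/(q-1)$ at each other element. Inequality~\eqref{hyper} holds for additive noise with law $\varpi$, with some exponent $p<2$ depending only on $q$ and $\varepsilon$. This is the general hypercontractivity theorem for finite product spaces~\cite[Ch.~10]{OD}. Step~1 then gives $(2/p-1)(1-h)v\le\Delta$.

Step~2 puts each remaining form $X_j$ in $U$ or in some $\theta X_b+U$. In Step~3, take $W=X_j-\theta X_b$. Gibbs' inequality gives
$$
H(X_b\mid W=x)\ \le\ -\tfrac12\,\E\bigl[\log_q\varpi(X_b)+\log_q\varpi(X_j)\bigm|W=x\bigr]+\log_q\sum_{y\in\F_q}\sqrt{\varpi(y)\,\varpi(\theta y+x)} .
$$
The first term averages to at most $h$. The second is $0$ if $x=0$, and at most $-c$ otherwise. Hence $H(X_b\mid W)\le h-c\alpha$, as required.

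\emph{Proposition~\ref{heads}.} The tuples must now come from distinct orbits of $G\times\F_q^*$. We allow nonzero scalar coefficients in the second condition defining $\cY$, and we keep one coordinate from each set of proportional coordinates. No character of $G$ takes a value in $\F_q^*\setminus\{1\}$. So proportional coordinates of a nonzero ideal are equal, and Steps~3 and~4 are unchanged. For $b\ne0$, distinct elements of $\cO_b$ do lie in distinct orbits of $G\times\F_q^*$, because a scalar other than $1$ changes the label. For $b=0$ we use only single messages.

\emph{Section V.} In~\eqref{MW}, the numbers $\phi_\pm$ are replaced by the Fourier coefficients of $\phi$ on $\F_q$. If $\phi$ takes values in $[z,1]$, its nontrivial coefficients have modulus at most $1-z$ times its mean, so~\eqref{real} holds. If $\phi(x)=\zeta^{\wt x}$ with $|\zeta|=z$, the trivial coefficient has modulus at most $\rho$, and the others have modulus at most $\beta\rho$, where now $\beta=(1+z)/(1+(q-1)z)<1$. Thus~\eqref{complex} holds with $\wt Y$ in place of $\|Y\|$. We make this replacement throughout, and the vector $\one$ no longer plays a special role.

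In Lemma~\ref{sharp}, only the term $Y=0$ is separated off. In Lemma~\ref{tails}, take $Q(\bmu)=C_0\,q^{4u|D(\bmu)|}$. In part (b), the $v$ symbols are all equal with probability $q^{1-v}$. Otherwise $\phi$ is a geometric mean of translates of $z^{\wt x}$ that are not all equal, so its mean is at most $(1-c)\rho$. In part (c), the sum for an unspoiled block with $y_i\ne0$ omits $Y=0$, so it has modulus at most $\gamma\rho^u$. We obtain~\eqref{fourth} with $q^{-2N}$ in place of $4^{-N}$. Since $H_q(1/10)<0.47$, the proof ends as before, with the threshold $q^{-N/5}$ in~\eqref{high}.
\end{proof}

Theorem~\ref{main} also applies to a coloring problem considered in~\cite{JV}. Let $\chi_d(n)$ be the least number of codes of minimum distance greater than $d$ that partition $\F_2^n$. For fixed $d/n\le0.499$, it is shown in~\cite{JV} that $\chi_d(n)=O(V(n,d)/n)$.

\begin{corollary}
Fix $\varepsilon>0$. If $\varepsilon n\le d\le(1/2-\varepsilon)n$, then $\chi_d(n)\le V(n,d)/n^{2-o(1)}$.
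\end{corollary}

\begin{proof}
Theorem~\ref{main} gives a code of distance at least $d+1$ and density $\alpha\ge n^{2-o(1)}/V(n,d)$ that consists of $M\le n$ cosets of a linear code $\cC_0$. Take $\lceil\alpha^{-1}\ln M\rceil$ independent random translates of this code. The expected number of the $M/\alpha$ cosets of $\cC_0$ left uncovered is at most $1/\alpha$. Give one color to each translate and one to each uncovered coset, resolving overlaps arbitrarily. For some choice of translates, this uses $O(\alpha^{-1}\log n)$ colors.
\end{proof}

Several questions remain open. We do not know whether the factor $n^{-o(1)}$ in~\eqref{main-eq} can be removed, or whether Theorem~\ref{qary} holds when $q$ is not a prime power. It would also be interesting to obtain~\eqref{main-eq} for linear codes. For this it would be enough to choose the map $b\mapsto w_b$ linear, which Lemma~\ref{greedy} does not do.

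In our construction both $m$ and $N$ are at most $n$, so it cannot give a gain beyond $n^2$. Whether the gain is superpolynomial is open, and so is the principal question raised in~\cite{JV}: can the logarithmic term in~\eqref{logform} be replaced by a term linear in $n$?

\begin{thebibliography}{99}

\bibitem{AGZ} E. B. Abuya, N. Gargava, and Y. Zhao, ``Stochastically evolving ellipsoids with symmetries,'' arXiv:2606.05105, 2026.

\bibitem{AKS} M. Ajtai, J. Koml\'os, and E. Szemer\'edi, ``A note on Ramsey numbers,'' \emph{J. Combin. Theory Ser. A}, vol.~29, pp.~354--360, 1980.

\bibitem{AlKS} N. Alon, M. Krivelevich, and B. Sudakov, ``List coloring of random and pseudo-random graphs,'' \emph{Combinatorica}, vol.~19, pp.~453--472, 1999.

\bibitem{BM} L. M. J. Bazzi and S. K. Mitter, ``Some randomized code constructions from group actions,'' \emph{IEEE Trans. Inform. Theory}, vol.~52, pp.~3210--3219, 2006.

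\bibitem{CJMS} M. Campos, M. Jenssen, M. Michelen, and J. Sahasrabudhe, ``A new lower bound for sphere packing,'' arXiv:2312.10026, 2023.

\bibitem{CCE} E. A. Carlen and D. Cordero-Erausquin, ``Subadditivity of the entropy and its relation to Brascamp-Lieb type inequalities,'' \emph{Geom. Funct. Anal.}, vol.~19, pp.~373--405, 2009.

\bibitem{FL} Y. Fan and L. Lin, ``Thresholds of random quasi-abelian codes,'' \emph{IEEE Trans. Inform. Theory}, vol.~61, 2015; arXiv:1306.5377.

\bibitem{GZ} P. Gaborit and G. Z\'emor, ``Asymptotic improvement of the Gilbert-Varshamov bound for linear codes,'' \emph{IEEE Trans. Inform. Theory}, vol.~54, pp.~3865--3872, 2008.

\bibitem{GGS} N. Gargava, M. Gr\"obner, and M. Simkin, ``A cyclotomic gluing construction for lattice sphere packings,'' arXiv:2610.12619, 2026.

\bibitem{Gilbert} E. N. Gilbert, ``A comparison of signalling alphabets,'' \emph{Bell Syst. Tech. J.}, vol.~31, pp.~504--522, 1952.

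\bibitem{HHLT} J. Hao, H. Huang, G. V. Livshyts, and K. Tikhomirov, ``Distribution of the minimum distance of random linear codes,'' \emph{IEEE Trans. Inform. Theory}, vol.~68, pp.~6388--6401, 2022.

\bibitem{JV} T. Jiang and A. Vardy, ``Asymptotic improvement of the Gilbert-Varshamov bound on the size of binary codes,'' \emph{IEEE Trans. Inform. Theory}, vol.~50, pp.~1655--1664, 2004.

\bibitem{Kasami} T. Kasami, ``A Gilbert-Varshamov bound for quasi-cyclic codes of rate $1/2$,'' \emph{IEEE Trans. Inform. Theory}, vol.~20, p.~679, 1974.

\bibitem{KLT} J. Kim, H. Liu, and T. Tran, ``Exponential decay of intersection volume with applications on list-decodability and Gilbert-Varshamov type bound,'' arXiv:2112.11274, 2021.

\bibitem{Klartag} B. Klartag, ``Lattice packing of spheres in high dimensions using a stochastically evolving ellipsoid,'' arXiv:2504.05042, 2025.

\bibitem{MWS} F. J. MacWilliams and N. J. A. Sloane, \emph{The Theory of Error-Correcting Codes}. North-Holland, 1977.

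\bibitem{OD} R. O'Donnell, \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.

\bibitem{Saglam} M. Saglam, ``Linear codes exceeding the Gilbert-Varshamov bound,'' arXiv:2612.08065, 2026.

\bibitem{TVZ} M. A. Tsfasman, S. G. Vl\u{a}du\c{t}, and T. Zink, ``Modular curves, Shimura curves, and Goppa codes, better than Varshamov-Gilbert bound,'' \emph{Math. Nachr.}, vol.~109, pp.~21--28, 1982.

\bibitem{Varshamov} R. R. Varshamov, ``Estimate of the number of signals in error correcting codes,'' \emph{Dokl. Akad. Nauk SSSR}, vol.~117, pp.~739--741, 1957.

\bibitem{Venkatesh} A. Venkatesh, ``A note on sphere packings in high dimension,'' \emph{Int. Math. Res. Not.}, no.~7, pp.~1628--1642, 2013.

\bibitem{VuWu} V. Vu and L. Wu, ``Improving the Gilbert-Varshamov bound for $q$-ary codes,'' \emph{IEEE Trans. Inform. Theory}, vol.~51, pp.~3200--3208, 2005.

\bibitem{YZ} C. Yuan and R. Zhu, ``A $\Theta(n)$-multiplicative improvement of the Gilbert-Varshamov bound for linear and quantum codes,'' arXiv:2611.16447, 2026.

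\end{thebibliography}

\end{document}
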